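# Convergence to the critical semi-wavefront without a comparison principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Diekmann–Kaper theory shows that the slowest semi-wavefront of a monostable convolution equation is unique, even when the nonlinearity is not monotone. We prove that, under the same Lipschitz condition, this wave attracts every bounded solution with nonzero localized data. The result holds in every dimension $d$. It gives the front position up to $o(1)$, including the logarithmic delay and a formula for the constant term. It covers Nicholson's blowflies equation with any delay, the Ricker and logistic integrodifference equations including their chaotic regimes, the Diekmann–Thieme epidemic model, and anisotropic nonlocal and lattice equations. We also show that the Lipschitz condition cannot be replaced by the KPP condition in the uniqueness theory: a smooth monostable Mackey–Glass type equation can have arbitrarily many wavefronts of minimal speed.

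## 1. Introduction

Diekmann and Kaper [DK] proved uniqueness of noncritical waves of a monostable convolution equation under the condition $|g(u)-g(v)|\le g'(0)|u-v|$. Aguerrea, Gomez and Trofimchuk [AGT] extended this to the critical wave and to delayed, nonlocal and lattice models. The critical wave matters because it is expected to be the profile with which a localized population invades. We prove that it is.

The best previous results that I know are the following.

* **Fisher–KPP equation.** Convergence with a logarithmic delay is due to Bramson [Br]; see also [NRR]. In $\mathbb R^d$, Gärtner [Gä] located the front up to $O(1)$, and Roquejoffre, Rossi and Roussier-Michon [RRR] up to $o(1)$. Ebert and van Saarloos [EvS] predicted formally that this behaviour is universal.
* **Other order-preserving equations.** In one dimension there are $o(1)$ results for branching random walks [A] and nonlocal diffusion [R], and $O(1)$ results in [Gr, BFRZ]. Faye, Roquejoffre and Zhang [FRZ] recently obtained $O(1)$ precision for the one-dimensional Kermack–McKendrick model and conjectured the $o(1)$ result. On $\mathbb Z^d$, Hu [Hu] proved a logarithmic upper bound in every direction. He proved the matching lower bound, and convergence up to a bounded phase, along the coordinate axes.
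* **Non-monotone Diekmann–Kaper equations.** For localized data, the spreading speed is known [T, HZ, YZ], as are level-set estimates obtained from the linearized equation [BS]. Stability theorems such as [So] require data with the same tail as the wave, which excludes compact support.
* **Other equations without comparison.** For the one-dimensional nonlocal Fisher–KPP equation, [BHR] locates the front up to $O(1)$. Avery and Scheel [AS] prove front selection for open sets of data near a front, under spectral assumptions.

The convergence theorem below needs no monotonicity, no smallness, no spectral assumption and no information on the dynamics behind the front.

## 2. Results

Let $\Gamma=\mathbb T\times\mathbb X$, where $\mathbb T\in\{\mathbb R,\mathbb Z\}$ and $\mathbb X\in\{\mathbb R^d,\mathbb Z^d\}$. Write $p=(t,x)$, and let $dp$ be the product of the Lebesgue or counting measures. We study the evolution form of the equation in [AGT]:

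$$u(p)=f(p)+\int_\Omega g_\omega\big(u(p-\xi(\omega))\big)\,K(d\omega),\qquad p\in\Gamma. \tag{1}$$

Here $K$ is a finite measure, and $\xi=(T,Y):\Omega\to\Gamma$ is measurable with $T>0$. The functions $u$ and $f$ are Borel, nonnegative and zero for $t<0$. The term $f$ carries the initial data. We assume $u\le M$, $\int f\,dp>0$, and the following.

**(K)** The image of $K$ under $\xi$ is not carried by a proper closed subgroup of $\Gamma$, and one of its convolution powers has a nonzero part absolutely continuous with respect to $dp$.

**(G)** The map $(\omega,s)\mapsto g_\omega(s)$ is measurable and $g_\omega(0)=0$. For some $\alpha,C>0$,
$$0<g_\omega(s)\le s,\qquad s-g_\omega(s)\le Cs^{1+\alpha}\qquad(0<s\le M).$$

**(C)** $\mathcal C$ is a compact set of nonzero linear forms $\ell(t,x)=\lambda\cdot x-\gamma t$. For some $\epsilon_0,C>0$ and all $\ell\in\mathcal C$,
$$\int e^{\ell(\xi)}dK=1,\qquad\int \ell(\xi)e^{\ell(\xi)}dK=0,$$
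$$\int e^{\ell(\xi)+\epsilon_0|\xi|}dK\le C,\qquad f(p)\le Ce^{-\ell(p)-\epsilon_0|p|}.$$

Condition (G) is the KPP condition, with the slope at zero absorbed into $K$. The equalities in (C) say that the characteristic function has a double root. Thus $\gamma/|\lambda|$ is the critical speed in the direction of $\lambda$. The set $\mathcal C$ may consist of a single form or of one form for each direction.

The Diekmann–Kaper condition, assumed only where stated, is

**(DK)** $|g_\omega(s)-g_\omega(s')|\le|s-s'|$ for $s,s'\in[0,M]$.

For $\ell\in\mathcal C$, let $\mathbb E$ denote expectation under the probability $\mathbb P=e^{\ell(\xi)}K$. Put
$$\tau=\mathbb ET,\quad w=\frac{\mathbb EY}{\tau},\quad \Sigma=\frac{\mathbb E[(Y-wT)(Y-wT)^\top]}{\tau},\quad\sigma^2=\lambda^\top\Sigma\lambda .$$
These depend continuously on $\ell$. By (K), $\Sigma$ is positive definite. By (C), $\ell(t,x)=\lambda\cdot(x-wt)$. Define
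$$A(\ell)=\int_\Gamma \ell(p)e^{\ell(p)}\Big(u(p)-\int u(p-\xi)\,dK\Big)dp,\qquad a(\ell)=\frac{2A(\ell)}{\tau\sigma^2\sqrt{(2\pi)^d\det\Sigma}},$$
$$\zeta_\ell(t,x)=\ell(t,x)+\frac{d+2}{2}\log t-\log a(\ell).$$

**Theorem 1 (position of the front).** Assume (K), (G), (C). The integral $A(\ell)$ converges absolutely, and $A$ is positive and continuous on $\mathcal C$. There is a constant $C$ such that the following hold for all $\ell\in\mathcal C$, with $\zeta=\zeta_\ell(t,x)$.

(a) For $t\ge1$, $\;u(t,x)\le C(1+\zeta^+)e^{-\zeta}$.

(b) For each $\delta>0$ there are $r,t_0>0$, independent of $\ell$, such that
$$|e^{\zeta}u(t,x)-\zeta|\le C+\delta\zeta\qquad\text{if } t\ge t_0,\ \ \zeta>0,\ \ |x-wt|\le r\sqrt t .$$

**Theorem 2 (convergence).** Assume also (DK). For each $\ell\in\mathcal C$, the wave equation
$$\phi(z)=\int g_\omega\big(\phi(z-\ell(\xi))\big)\,dK \tag{2}$$
has exactly one Borel solution $\phi_\ell:\mathbb R\to[0,M]$ with $\phi_\ell(z)\sim ze^{-z}$ as $z\to+\infty$. It is positive and jointly continuous in $(\ell,z)$. For every $B>0$ and every function $\epsilon(t)\to0$,
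$$\sup\Big\{\big|u(t,x)-\phi_\ell(\zeta_\ell(t,x))\big|:\ \ell\in\mathcal C,\ \zeta_\ell(t,x)\ge-B,\ |x-wt|\le\epsilon(t)\sqrt t\Big\}\xrightarrow[t\to\infty]{}0 .$$

We spell this out for the Mackey–Glass type equation
$$u_t=\Delta u-u+b(u(t-h,x)),\qquad x\in\mathbb R^d,\quad h\ge0. \tag{3}$$
When $b'(0)>1$, define $\gamma(\lambda)>0$ by $\gamma+1-\lambda^2=b'(0)e^{-\gamma h}$. Let $c_*=\min_{\lambda>0}\gamma(\lambda)/\lambda$, attained at $\lambda_*$.

**Corollary 3.** Let $b$ be bounded, positive on $(0,\infty)$ and $C^{1,\alpha}$ near $0$, with $b(0)=0$ and Lipschitz constant $b'(0)>1$. Let the initial history be continuous, nonnegative, nonzero and compactly supported. Then there is a continuous $s:S^{d-1}\to\mathbb R$ such that, with
$$m(t,e)=c_*t-\frac{d+2}{2\lambda_*}\log t+s(e),$$
we have
$$u(t,x)-\Phi\big(|x|-m(t,x/|x|)\big)\longrightarrow0\qquad(t\to\infty)$$
uniformly on $\{|x|\ge m(t,x/|x|)-B\}$, for every $B$. Here $\Phi$ is the critical semi-wavefront.

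If the iterates of $b$ converge to some $\kappa>0$ locally uniformly on $(0,\infty)$, then $\Phi(-\infty)=\kappa$ and the convergence is uniform on $\mathbb R^d$.

For Nicholson's equation, $b(u)=rue^{-u}$, the first conclusion holds for all $r>1$ and all $h$. The second holds for $1<r\le e^2$ and all $h$.

**Further examples.** In each case (C) amounts to the usual requirement that the critical speed be attained inside the domain of the characteristic function, together with fast decay of the data.

1. *Integrodifference equations* $u_{n+1}=J*b(u_n)$, with $J$ a probability density. Take $\xi=(1,y)$, $K=b'(0)J(y)dy$ and $g=b/b'(0)$. Conditions (G) and (DK) hold for the Ricker map $rue^{-u}$ for all $r>1$. They hold for the logistic map $ru(1-u)$ when $1<r<4$ and $\sup u_0<1$.
2. *Nonlocal and lattice equations* $u_t=J*u-u+\mathcal R(u)$, with $\mathcal R\in C^{1,\alpha}$. As in [AGT, §6.1], add $\mu u$ to both sides, with $\mu$ large, and apply Duhamel's formula. Theorem 1 applies if $\mathcal R(u)\le\mathcal R'(0)u$. This gives the lower bound in the directions not covered by [Hu]. Theorem 2 applies if $\mathcal R'\le\mathcal R'(0)$, and then the phase converges.
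3. *The epidemic model of* [D, T]. This is (1) with $g(u)=1-e^{-u}$. The model of [FRZ] reduces to it, and Theorem 2 gives the $o(1)$ asymptotics anticipated there, in every dimension.

Solar and Trofimchuk [ST] proved uniqueness of semi-wavefronts for (3) under the one-sided condition $b'\le b'(0)$. Our last theorem shows that this cannot be weakened to $b(u)\le b'(0)u$.

**Theorem 4 (non-uniqueness).** Let $d=h=1$. For every $n$ there is a bounded $b\in C^\infty([0,\infty))$ with the following properties.

* $b(0)=0$, $b'(0)>1$, and $0<b(u)\le b'(0)u$ for $u>0$.
* $b$ has exactly one positive fixed point $\kappa$, and $b'(\kappa)=0$.
* Equation (3) has at least $n$ positive wavefronts of speed $c_*$ connecting $0$ to $\kappa$, no two of which are translates.

This $b$ is not unimodal, so the theorem does not decide the unimodal case.

**Method and credit.** We view $e^\ell u$ as the occupation density of a killed random walk. The killing depends on $u$, but crude bounds on it suffice to identify $e^\ell u$ at distance $\sqrt t$ ahead of the front. A backward walk carries this information to the front. Finally, the Diekmann–Kaper inequality is applied to the difference between the upper and lower limits of $u$.

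Exponential tilting and killed walks are standard for branching random walks [A]. Matching with the diffusive zone comes from [EvS, NRR]. Moment identities like the one defining $A$ appear in [BBD], and [Hu] passes from a weighted mass bound to an upper bound much as we do. We also use Stone's splitting [St] and the half-relaxed limits of [BP].

## 3. Preliminaries

All constants and all limits are uniform in $\ell\in\mathcal C$ unless we say otherwise. Since $u\le M$, we may decrease $\alpha$ so that $\alpha\le1$ and $\mathbb Ee^{2\alpha|\ell(\xi)|}\le C$.

Write $t(p)$ for the time coordinate of $p$. Choose coordinates $y=y(p)\in\mathbb R^d$, linear in $x-wt$, such that
$$\mathbb E\,y(\xi)=0,\qquad\mathbb E\,y(\xi)y(\xi)^\top=\tau\,\mathrm{Id},\qquad\ell=\sigma y_1 .$$
Let $S_n$ be the random walk with steps distributed as $\xi$ under $\mathbb P$. Chernoff's inequality gives
$$\mathbb P(t(S_n)\le s)\le e^{s-cn},\qquad\text{and}\qquad \mathbb P(t(S_n)>s)\le e^{-cs}\ \text{ if } n\tau\le s/2. \tag{4}$$

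Put $v=e^\ell u$ and $F=e^\ell f$. Put $q_\omega=g_\omega(u)/u\in(0,1]$, with $q_\omega=1$ where $u=0$. Equation (1) becomes
$$v(p)=F(p)+\mathbb E[(q_\omega v)(p-\xi)]=F(p)-D(p)+\mathbb Ev(p-\xi), \tag{5}$$
where
$$0\le D(p)=\mathbb E[((1-q_\omega)v)(p-\xi)]\le C\,\mathbb E[(v^{1+\alpha}e^{-\alpha\ell})(p-\xi)]. \tag{6}$$
In this notation, $A=\int\ell\,(F-D)\,dp$.

For large $\beta$,
$$\mathbb Ev(p-S_n)\le Me^{\ell(p)+\beta t}\Big(\int e^{-\beta T}dK\Big)^n\to0 .$$
So $v$ is the sum of the series obtained by iterating the first equality in (5). Using (4),
$$v(p)\le\sum_{n\ge0}\mathbb EF(p-S_n)\le C(1+t),\qquad v(p)\le Me^{\ell(p)}. \tag{7}$$
For every bounded stopping time $\rho$, (5) gives
$$v(p)=\mathbb Ev(p-S_\rho)+\mathbb E\sum_{k<\rho}(F-D)(p-S_k). \tag{8}$$

**Lemma 5.** Let $r\ge1$, $0<z<r$, and $W_k=z\pm\ell(S_k)$, with either fixed sign. Let $\rho$ be the exit time of $W$ from $(0,r)$, and let $O=\operatorname{dist}(W_\rho,[0,r])$. Then, for each $\beta>0$,
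$$\mathbb E\sum_{k<\rho}e^{-\beta W_k}\le C_\beta,\qquad \mathbb EO^2\le C,\qquad\mathbb EW_\rho^+\le z+C,\qquad\mathbb E\rho\le C(1+z)r .$$
Also, for every real $z$ and $n\ge1$,
$$\mathbb P\big(\min_{k\le n}W_k>0\big)\le C(1+z^+)/\sqrt n. \tag{9}$$

*Proof.* It suffices to treat small $\beta$. A step $\Delta$ of $W$ is centred and nondegenerate, so $\mathbb E\min(e^{-\beta\Delta},L)\ge1+c$ for large $L$. The bounded function $\Lambda(z)=\min(e^{-\beta z},L)$ therefore satisfies
$$\mathbb E\Lambda(z+\Delta)-\Lambda(z)\ge ce^{-\beta z}\qquad(z>0).$$
Summing up to time $\rho$ proves the first bound. It also shows that $\mathbb E\rho<\infty$.

Next, $\mathbb Ee^{-\beta W_\rho}\le\mathbb E\sum_{k<\rho}e^{-\beta W_{k+1}}\le C$. The same holds for $r-W$, so $\mathbb EO^2\le C$. Wald's identity $\mathbb EW_\rho=z$ gives the third bound. Wald's second identity and $W_\rho^2\le2rW_\rho^++O^2$ give the fourth.

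Inequality (9) is trivial unless $0<z<\sqrt n$. In that case take $r=\sqrt n$ and bound the probability by $\mathbb EW_\rho^+/r+\mathbb E\rho/n$. ∎

## 4. The amplitude

**Lemma 6.** For $r,s\ge1$,
$$\int_{|p|>r}|\ell|\,(F+D)\,dp\le Cr^{-1/5},\qquad\int_{t\le s}v\,dp\le C\sqrt s . \tag{10}$$
The function $A$ is continuous and positive.

*Proof.* Let $X_n=X_0+S_n$, where $X_0$ is distributed according to the finite measure $F\,dp$. Write $\mathbf P,\mathbf E$ for the resulting unnormalized measure and integral, and put $Z_n=\ell(X_n)$.

If the step from $X_n$ to $X_{n+1}$ uses $\omega\in\Omega$, declare it fatal with probability $1-q_\omega(X_n)$. Let $N\ge1$ be the index of the first fatal step. The walk continues after time $N$. The series for $v$ and the definition of $D$ say that
$$v\,dp=\sum_{n\ge0}\mathbf P(X_n\in dp,\ N>n),\qquad D\,dp=\mathbf P(X_N\in dp,\ N<\infty). \tag{11}$$

*Step 1: the walk dies near $\ell=0$.* Put $L_n=n^{1/10}$. Let $\varepsilon_n$ denote any quantity bounded by $Ce^{-cL_n}$. Outside an event of measure at most $Ce^{-cn}$ we have $\max_{k\le n}|X_k|\le C_1n$.

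By (7), the integral of $v$ over $\{|p|\le C_1n,\ \ell\le-L_n\}$ is at most $Cn^{d+1}e^{-L_n}$. On $\{|p|\le C_1n,\ \ell\ge L_n\}$, (7) and (G) give $1-q_\omega\le C(ne^{-L_n})^\alpha$. Hence
$$\mathbf P(\exists k\le n:\ k<N,\ Z_k\le-L_n)\le\varepsilon_n, \tag{12}$$
$$\mathbf P(N=n+1,\ Z_n\ge L_n)\le\varepsilon_n. \tag{13}$$
From (9) and (12),
$$\mathbf P(N>n)\le CL_nn^{-1/2}+\varepsilon_n\le Cn^{-2/5}. \tag{14}$$

The steps have exponential tails, so (12) and (13) imply
$$\mathbf P(N=n+1,\ |Z_{n+1}|>2L_n)\le\varepsilon_n .$$
Since $\mathbf EZ_n^4\le Cn^4$, Cauchy–Schwarz and (14) give
$$\mathbf EZ_N^2\le C+4\,\mathbf EN^{1/5}\le C .$$
Also $\mathbf P(|X_N|>r)\le Cr^{-2/5}$ by (14). Another use of Cauchy–Schwarz, with (11), proves the first bound in (10).

The function $e^{-\ell}(F-D)$ is bounded and independent of $\ell$. The uniform tail bound therefore shows that $A$ converges absolutely and is continuous.

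*Step 2: the sharp mass bound.* By optional stopping,
$$\mathbf E[Z_n;N>n]=\mathbf EZ_0-\mathbf E[Z_N;N\le n].$$
By (12) and (14), $\mathbf E[Z_n^-;N>n]\le CL_nn^{-2/5}+\varepsilon_n\to0$. Consequently
$$\mathbf E[Z_n^+;N>n]\le C,\qquad\mathbf E[Z_n^+;N>n]\to A. \tag{15}$$
Apply the Markov property at time $n$, together with (9) and (12):
$$\mathbf P(N>2n)\le\varepsilon_n+Cn^{-1/2}\,\mathbf E[1+Z_n^++L_{2n};N>n]\le Cn^{-1/2}.$$
Now (11) and (4) give
$$\int_{t\le s}v\,dp\le C\sum_{n\ge0}\min\big((n+1)^{-1/2},e^{s-cn}\big)\le C\sqrt s .$$

*Step 3: positivity.* Fix $\ell$. We have $q_\omega>0$, and $\ell(\xi)>0$ with positive probability. So there are $c_1,C_2>0$ such that
$$\mathcal A_m=\{N>m,\ Z_m\ge c_1m,\ |X_m|\le C_2m\}$$
has positive measure for all large $m$. Let $\mathbf P',\mathbf E'$ refer to conditioning on $\mathcal A_m$. The proof of (13) applies under $\mathbf P'$ for $n\ge m$, with constants independent of $m$.

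Let $\rho=\min\{n\ge m:Z_n\le L_n\}$. By (9), $\mathbf P'(\rho>m+k)\le Cm/\sqrt k$, and so $\mathbf E'L_\rho\le Cm^{1/5}$. For $n\ge m$, stopping at $\rho\wedge N\wedge n$ gives
$$\mathbf E'[Z_n;\rho\wedge N>n]\ge c_1m-\mathbf E'L_\rho-\sum_{k\ge m}\mathbf E'\big[|Z_{k+1}|;\ N=k+1,\ Z_k\ge L_k\big].$$
The sum is bounded, by (13) and Cauchy–Schwarz. The right side is thus at least $c_1m-Cm^{1/5}-C$. Fix $m$ so that this exceeds $1$. Then (15) yields $A\ge\mathbf P(\mathcal A_m)>0$. ∎

## 5. The diffusive scale

Write $p^R=(t/R^2,\,y/R)$ and $G_s(y)=(2\pi s)^{-d/2}e^{-|y|^2/2s}$. On $\mathcal H=\{t>0,\ y_1>0\}$ define
$$\mathcal V(t,y)=\frac{2A}{\tau\sigma}\,\frac{y_1}{t}\,G_t(y).$$

**Lemma 7.** For $\varphi\in C_c(\mathcal H)$,
$$\frac1R\int v(p)\varphi(p^R)\,dp\longrightarrow\int_{\mathcal H}\mathcal V\varphi\,dt\,dy\qquad(R\to\infty).$$

*Proof.* By the mass bound in (10), we may assume $\varphi$ is smooth. Let $\varphi^o$ be its odd extension in $y_1$. For $t\ge0$ set
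$$\psi(t,\cdot)=\int_0^\infty G_s*\varphi^o(t+s,\cdot)\,ds .$$
This function is odd in $y_1$, has bounded derivatives, and vanishes for $t$ larger than some $t_1$. It solves $\psi_t+\frac12\Delta\psi=-\varphi^o$. Taylor's formula gives
$$\psi(p^R)-\mathbb E\psi((p+\xi)^R)=\tau R^{-2}\varphi^o(p^R)+O(R^{-3})\mathbf 1_{\{t\le t_1R^2\}}.$$
Multiply (5) by $R\psi(p^R)$, integrate, and use the mass bound:
$$\frac\tau R\int v(p)\varphi^o(p^R)\,dp+O(R^{-1})=\int(F-D)(p)\,R\psi(p^R)\,dp .$$

On the left, the region $y_1<0$ contributes $o(1)$, because $v\le Me^\ell$. On the right, oddness gives
$$|R\psi(p^R)-y_1\partial_{y_1}\psi(0)|\le C|y_1|\min(1,|p^R|).$$
By (10), the right side tends to $(A/\sigma)\,\partial_{y_1}\psi(0)$. Integration by parts shows that
$$\partial_{y_1}\psi(0)=2\int_{\mathcal H}\frac{y_1}{s}\,G_s(y)\,\varphi(s,y)\,ds\,dy .\qquad∎$$

To obtain pointwise convergence we run the walk for a random number of steps. This smooths in time as well as in space.

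Fix $\eta>0$ and put $m=\lfloor\eta R^2/\tau\rfloor$. Let $I\le3m$ be the sum of a binomial$(m,\frac12)$ variable and two uniform variables on $\{0,\dots,m-1\}$. All three are independent of each other and of the walk.

Let $\varrho_\eta$ be the density of $\eta(\frac12+U_1+U_2)$, where $U_1,U_2$ are independent and uniform on $[0,1]$. Put $\mathcal K_\eta(s,y)=\varrho_\eta(s)G_s(y)$. This is a bounded, uniformly continuous probability density. As $\eta\to0$ it is an approximate identity, and it tends to zero uniformly outside any neighbourhood of the origin.

**Lemma 8.** For fixed $\eta$, the law of $S_I$ is the sum of a measure $H(p)\,dp$ and a positive measure of mass $O(e^{-cR^2})$, where
$$\sup_p\Big|\sqrt{\det\Sigma}\,R^{d+2}H(p)-\mathcal K_\eta(p^R)\Big|\to0\qquad(R\to\infty).$$

*Proof.* Let $P$ be the law of $\xi$, and let $Q=(\delta_0+P)/2$. The dual group of $\Gamma$ is a product of lines and circles. On it, $S_I$ has characteristic function
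$$\hat Q^m\Big(\frac1m\sum_{i<m}\hat P^i\Big)^2. \tag{16}$$

By (K), some power of $P$ dominates a nonzero measure $\varphi\,dp$, where $\varphi\ge0$ is bounded, compactly supported and independent of $\ell$. Hence $Q^{*n_0}=\nu+\nu'$ for some $n_0$, with $\nu=c\,(\varphi*\varphi)\,dp$ and $\nu'\ge0$. Here $\hat\nu$ is integrable and $\|\nu'\|<1$.

Write $m=jn_0+i$ with $0\le i<n_0$, and expand $Q^{*m}=Q^{*i}*(\nu+\nu')^{*j}$. The term containing $\nu'^{*j}$ has exponentially small mass and gives the remainder in the lemma. What is left of the law of $S_I$ has a continuous density $H$ with
$$|\hat H|\le j\,|\hat\nu|\,\max\big(|\hat Q|^{n_0},\|\nu'\|\big)^{j-1}.$$

Outside any neighbourhood of zero, $\sup|\hat Q|<1$. On compact sets this follows from $|\hat Q|^2\le1-\frac12(1-\operatorname{Re}\hat P)$, since (K) implies $\hat P\ne1$ off the origin. Near infinity it follows from $|\hat Q|^{n_0}\le|\hat\nu|+\|\nu'\|$. This region therefore contributes an exponentially small amount to the inversion integral for $H$.

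Near zero we may replace $\hat H$ by (16), again with an exponentially small error. Write the characters as $e^{i(\theta_0t+\theta\cdot y)}$. Then
$$1-\hat P=\tau\big(-i\theta_0+\tfrac12|\theta|^2\big)+o(|\theta_0|+|\theta|^2),\qquad1-\operatorname{Re}\hat P\ge c(\theta_0^2+|\theta|^2).$$
The second estimate holds because the support of $P$ spans $\mathbb R^{1+d}$.

Replace $(\theta_0,\theta)$ by $(\theta_0/R^2,\theta/R)$. Then (16) converges locally uniformly to
$$\int\varrho_\eta(s)e^{s(i\theta_0-|\theta|^2/2)}ds=\hat{\mathcal K}_\eta(\theta_0,\theta).$$
It is dominated by the integrable function $Ce^{-c|\theta|^2}\min(1,\theta_0^{-2})$. The change of frequency variables has Jacobian $R^{-d-2}(\det\Sigma)^{-1/2}$. Fourier inversion completes the proof. ∎

**Proposition 9.** We have
$$v(t,x)\le C(1+t)^{-(d+1)/2}. \tag{17}$$
For each $\epsilon>0$, uniformly on $\{\ell(p)\ge\epsilon\sqrt t,\ |y|\le\sqrt t/\epsilon\}$,
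$$v(p)=(1+o(1))\,a\,\ell(p)\,t^{-(d+2)/2}e^{-|y|^2/2t}\qquad(t\to\infty). \tag{18}$$

*Proof.* Put $R=\sqrt t$ and let $\eta\le1/12$. By (4), outside an event of probability $e^{-cR^2}$, all the points $p-S_k$ with $k\le3m$ have time at least $t/2$. The terms containing $F$ in (8), up to time $3m$, are therefore exponentially small.

Take $\eta=1/12$, apply (8) conditionally on $I$, and discard $D$. Lemma 8, (7) and (10) give, for large $R$,
$$v(p)\le CR^{-d-2}\int_{t(p')\le t}v(p')\,dp'+Ce^{-cR^2}\le CR^{-d-1}.$$
Together with (7), this proves (17). In particular $v$ is bounded, so (6) gives $D\le Ce^{-\alpha\ell}$.

For (18), it suffices to consider sequences along which $\ell$ converges and $p^R\to p_*\in\mathcal H$. Choose $r$ so that the closed ball $\bar B(p_*,2r)$ lies in $\mathcal H$. Let $\rho=\min\{k:|S_k^R|>r\}$. The inequalities of Markov and Kolmogorov give $\mathbb P(\rho\le3m)\le C_r\eta$.

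Before time $\rho$ we have $D(p-S_k)\le Ce^{-cR}$. Applying (8) at $\rho\wedge I$, and then (17), gives
$$R^{d+1}\,|v(p)-\mathbb Ev(p-S_I)|\le C_r\eta+o(1).$$
By Lemma 8 and the mass bound,
$$\sqrt{\det\Sigma}\,R^{d+1}\,\mathbb Ev(p-S_I)=\frac1R\int\mathcal K_\eta\big(p_*-(p')^R\big)\,v(p')\,dp'+o(1).$$

Split this integral with a continuous cutoff $\chi$ that equals $1$ on $B(p_*,r)$ and is supported in $B(p_*,2r)$. The outer part is at most $C\sup_{|\cdot|\ge r}\mathcal K_\eta$. By Lemma 7, the inner part tends to $\int\chi\,\mathcal K_\eta(p_*-\cdot)\,\mathcal V$. Letting $\eta\to0$ shows that
$$\sqrt{\det\Sigma}\,R^{d+1}v(p)\to\mathcal V(p_*),$$
which is (18). ∎

## 6. Proof of Theorem 1

The assertions about $A$ are in Lemma 6. Fix $p=(t,x)$ with $R=\sqrt t$ large, and write $\zeta=\zeta_\ell(p)$. Freeze the logarithmic shift at time $t$ by setting
$$\zeta_*(p')=\ell(p')+(d+2)\log R-\log a,$$
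$$V=e^{\zeta_*}u=a^{-1}R^{d+2}v,\qquad\tilde D=a^{-1}R^{d+2}D .$$
Then $V\le M$ where $\zeta_*\le0$. By (17), $V\le CR$ at times at least $t/4$, and $V,\tilde D\le CR^{d+2}$ everywhere.

Put $p_k=p-S_k$ and $W_k=\zeta_*(p_k)$, so that $W_0=\zeta$. Let $0<\epsilon\le1$, and suppose $0<\zeta<\epsilon R$. Let $\rho$ be the exit time of $W$ from $(0,\epsilon R)$, and put
$$n=\lfloor R^2/(4\tau)\rfloor,\qquad\bar\rho=\rho\wedge n,\qquad\mathcal E=\{t(S_n)\le t/2\}.$$
By (4), $\mathbb P(\mathcal E^c)\le e^{-cR^2}$. So (8) gives
$$V(p)=\mathbb E[V(p_{\bar\rho});\mathcal E]-\mathbb E\sum_{k<\bar\rho}\tilde D(p_k)+o(1). \tag{19}$$

**Part (a).** We must show $V(p)\le C(1+\zeta^+)$. This is already known if $t$ is bounded, if $\zeta\le0$, or if $\zeta\ge R$. Otherwise take $\epsilon=1$ in (19). Lemma 5 gives
$$V(p)\le M+1+CR\big(\mathbb P(W_\rho\ge R)+\mathbb P(\rho>n)\big)\le C(1+\zeta).$$

**Part (b).** By (a), $V\le C(1+\zeta_*^+)$ at all times in $[t/4,t]$. Insert this in (6), treating steps with $T>t/4$ separately. We obtain
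$$\tilde D(p')\le Ce^{-\alpha\zeta_*(p')/2}+Ce^{-cR^2}\qquad\text{if } t(p')\in[t/2,t],\ \ \zeta_*(p')>0 .$$
By the first bound of Lemma 5, the expected sum in (19) is at most $C$. Since $\mathbb EW_{\bar\rho}=\zeta$,
$$|V(p)-\zeta|\le C+\mathbb E\big|V(p_{\bar\rho})\mathbf 1_{\mathcal E}-W_{\bar\rho}\big|. \tag{20}$$

Now let $\epsilon$ be small, $R\ge R_0(\epsilon)$, $\zeta>0$ and $|y(p)|\le\epsilon^2R$. Then $\zeta<\epsilon R$. The constants $C$ in (20) and below do not depend on $\epsilon$. Define the bad event
$$\mathcal B=\mathcal E^c\cup\{\rho>n\}\cup\{t(S_\rho)>\epsilon^{1/4}R^2\}\cup\{|y(S_\rho)|>\epsilon^{1/4}R\}.$$
Wald's identities give $\mathbb E\,t(S_\rho)=\tau\,\mathbb E\rho$ and $\mathbb E|y(S_\rho)|^2=d\tau\,\mathbb E\rho$. Lemma 5 gives $\mathbb E\rho\le C(1+\zeta)\epsilon R$. Hence
$$\mathbb P(\mathcal B)\le C\sqrt\epsilon\,(1+\zeta)/R .$$

Let $O$ be the overshoot from Lemma 5. We bound the random variable in (20) in three cases.

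* On $\mathcal B$ it is at most $CR+O$.
* Off $\mathcal B$, if $W_\rho\le0$, it is at most $M+O$.
* Off $\mathcal B$, if $W_\rho\ge\epsilon R$, it is at most $C\epsilon^{1/4}W_\rho$. This follows from (18), because $\ell(p_\rho)$ and $W_\rho$ differ by at most $C\log R$, while $t(p_\rho)/t\in[1-\epsilon^{1/4},1]$ and $|y(p_\rho)|\le2\epsilon^{1/4}R$.

Taking expectations and using Lemma 5 gives $|V(p)-\zeta|\le C+C\epsilon^{1/4}\zeta$. This proves (b). ∎

## 7. Proof of Theorem 2

The next lemma plays the role of the critical-case lemma in [AGT, §5].

**Lemma 10.** Let $U\ge0$ be Borel, with $U(z)\le Ce^z$ on $\mathbb R$ and $U(z)=o(z)$ as $z\to+\infty$. If $U(z)\le\mathbb EU(z-\ell(\xi))$ for all $z$, then $U\equiv0$.

*Proof.* Fix $z$, $B>|z|$ and $\delta>0$. Choose $r>|z|+1$ so that $U(z')\le\delta(z'+B)$ for $z'\ge r$. Stop the submartingale $U(z-\ell(S_k))$ when the walk leaves $(-B,r)$, an interval on which $U$ is bounded. Lemma 5 gives
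$$U(z)\le Ce^{-B}+\delta(z+B+C).$$
Let $\delta\to0$, and then $B\to\infty$. ∎

Call a sequence $(\ell_j,p_j)\in\mathcal C\times\Gamma$ *admissible for* $(\ell,z)$ if
$$\ell_j\to\ell,\qquad t_j\to\infty,\qquad|x_j-w(\ell_j)t_j|=o(\sqrt{t_j}),\qquad\zeta_{\ell_j}(p_j)\to z .$$

Such sequences exist for every $(\ell,z)$, even within $\mathbb Z^{1+d}$. To see this, suppose that $\lambda_1\ne0$. For each $\delta>0$, the positive integers $t$ with $\operatorname{dist}(wt,\mathbb Z^d)<\delta$ have bounded gaps. Along them, $\frac{d+2}2\log t$ tends to infinity with increments tending to zero. So it comes arbitrarily close to every residue modulo $\lambda_1$ infinitely often. Take the lattice point nearest to $wt$, change its first coordinate by $O(\log t)$, and let $\delta\to0$.

Let $\overline\phi(\ell,z)$ and $\underline\phi(\ell,z)$ be the supremum and infimum of the limit points of $u(p_j)$ over all admissible sequences. By a diagonal argument both are attained, $\overline\phi$ is upper semicontinuous, and $\underline\phi$ is lower semicontinuous. Theorem 1(b) gives
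$$|e^z\overline\phi-z|\le C,\qquad|e^z\underline\phi-z|\le C\qquad(z>0). \tag{21}$$

If $(\ell_j,p_j)$ is admissible for $(\ell,z)$, then $f(p_j)\to0$ by (C). Moreover, for each fixed $\xi$, the sequence $(\ell_j,p_j-\xi)$ is admissible for $(\ell,z-\ell(\xi))$.

Take admissible sequences with points $p_j$ and $p_j'$ that attain $\overline\phi(\ell,z)$ and $\underline\phi(\ell,z)$. By (1) and (DK),
$$|u(p_j)-u(p_j')|\le o(1)+\int|u(p_j-\xi)-u(p_j'-\xi)|\,dK .$$
The integrands are bounded and $K$ is finite, so Fatou's lemma gives
$$(\overline\phi-\underline\phi)(\ell,z)\le\int(\overline\phi-\underline\phi)(\ell,z-\ell(\xi))\,dK .$$
By (21), $U(z)=e^z(\overline\phi-\underline\phi)(\ell,z)$ is bounded. It satisfies the hypotheses of Lemma 10 and therefore vanishes.

Thus $\phi_\ell:=\overline\phi(\ell,\cdot)=\underline\phi(\ell,\cdot)$ is jointly continuous, and $u(p_j)\to\phi_\ell(z)$ along every admissible sequence. Dominated convergence in (1) gives (2), and (21) gives $\phi_\ell(z)\sim ze^{-z}$.

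If $\phi_\ell$ had a zero, it would have a largest one. Equation (2) fails at that point, because $\ell(\xi)<0$ on a set of positive measure. So $\phi_\ell>0$. If $\phi$ is another solution with the same asymptotics, Lemma 10 applied to $e^z|\phi-\phi_\ell|$ shows that $\phi=\phi_\ell$.

Finally, suppose the uniform convergence fails along some sequence. Pass to a subsequence on which $\ell_j$ converges and $\zeta_{\ell_j}(p_j)$ converges in $[-B,+\infty]$. If the limit is finite, the sequence is admissible and the difference tends to zero. If it is infinite, both terms tend to zero, by Theorem 1(a) and (21). Either case is a contradiction. ∎

## 8. Proof of Corollary 3

The solution of (3) is bounded because $b$ is. Duhamel's formula shows that $u\mathbf 1_{\{t\ge0\}}$ solves (1) with
$$g=b/b'(0),\qquad\xi(s,y)=(s+h,y),\qquad K=b'(0)\,e^{-s}G_{2s}(y)\,ds\,dy\quad(s>0),$$
$$f(t,\cdot)=e^{t(\Delta-1)}u(0,\cdot)+\int_{(t-h)^+}^te^{s(\Delta-1)}\,b(u(t-s-h,\cdot))\,ds .$$
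Conditions (K), (G) and (DK) are immediate.

When $1+\gamma>|\lambda|^2$, we have
$$\int e^{\lambda\cdot Y-\gamma T}dK=\frac{b'(0)e^{-\gamma h}}{1+\gamma-|\lambda|^2}.$$
The minimum defining $c_*$ is attained, since $\gamma(0)>0$ and $\gamma(\lambda)>\lambda^2-1$. For $e\in S^{d-1}$ put $\ell_e=\lambda_*(e\cdot x-c_*t)$. The function $\theta\mapsto\int e^{\theta\ell_e(\xi)}dK$ is finite near $\theta=1$ and takes its minimum value $1$ there. This gives the equalities in (C). The strict inequality $1+\lambda_*c_*>\lambda_*^2$ gives the exponential moment.

Compact support of the data implies $f\le Ce^{-\lambda\cdot x+(|\lambda|^2-1)t}$ for $\lambda$ in any bounded set. Taking $\lambda=\lambda_*e+\epsilon x/|x|$, with $\epsilon$ small, gives the last bound in (C).

By symmetry, $w(\ell_e)=c_*e$ and equation (2) does not depend on $e$. Put
$$\Phi(z)=\phi_{\ell_e}(\lambda_*z),\qquad s(e)=\lambda_*^{-1}\log a(\ell_e).$$
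For $e=x/|x|$ we have $\zeta_{\ell_e}(t,x)=\lambda_*(|x|-m(t,e))$. Theorem 2 gives convergence where this quantity is bounded, and Theorem 1(a) covers the region where it is large. This proves the first assertion.

For the second assertion we first bound $u$ from below behind the front. Let $\psi$, with $\max\psi=\psi(0)=1$, be the principal Dirichlet eigenfunction of $-\Delta$ in a ball $B_L$. Choose $L$ so large that its eigenvalue $\mu$ satisfies $1+\mu<b'(0)$. For small $\epsilon$,
$$b(u)\ge(1+\mu)\min(u,\epsilon)\qquad(0\le u\le M).$$
Hence, if $u\ge\epsilon\psi(\cdot-x)$ during $[t_0-h,t_0]$, the inequality persists for all later times. This follows from the linear maximum principle on successive intervals of length $h$, or from ordinary comparison if $h=0$.

For large $|x|$, let $t_x$ be the large time at which $m(t_x,x/|x|)=|x|$. The first assertion and $\Phi>0$ give $u\ge\epsilon$ on $[t_x-h,t_x]\times B_L(x)$, with $\epsilon$ independent of $x$. For $x$ in a bounded set we use instead that $u>0$ for $t>h$. Thus, for large $t$, $u$ is bounded below by a positive constant on $\{|x|\le m(t,x/|x|)\}$.

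Let $u_-$ and $u_+$ be the lower and upper limits of $u$ as $t\to\infty$ and $m(t,x/|x|)-|x|\to\infty$. Then $u_->0$. Duhamel's formula and Fatou's lemma give
$$\min_{[u_-,u_+]}b\le u_-\le u_+\le\max_{[u_-,u_+]}b .$$
So $[u_-,u_+]\subset b([u_-,u_+])$. Iterating this inclusion forces $u_-=u_+=\kappa$. Combined with the first assertion, this gives $\Phi(-\infty)=\kappa$ and uniform convergence on $\mathbb R^d$. ∎

## 9. Proof of Theorem 4

The idea is to start from profiles that overshoot $\kappa$, and to add thin bumps to $b$ near the overshoot level. A bump has a much larger effect on a profile that grazes it than on one that crosses it.

Put $r=e^{9/4}$ and $\kappa=0.16\,r\approx1.52$. We take
$$b(u)=ru\quad(0\le u\le1),\qquad b(u)=\kappa+\chi(u)\quad(u\ge1),$$
with $\chi\ge0$ to be chosen. A wave $\varphi(x+\frac32t)$ solves
$$\varphi''(s)-\tfrac32\varphi'(s)-\varphi(s)+b\big(\varphi(s-\tfrac32)\big)=0. \tag{22}$$
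The convex function $\lambda^2-\frac32\lambda-1+re^{-3\lambda/2}$ has a double zero at $\lambda=\frac32$. Hence $c_*=\frac32$, and the functions
$$\psi_\theta(s)=\big(1-(0.48-\theta)s\big)e^{3s/2}$$
solve the linearization of (22) at zero.

For small $\theta\ge0$ they have the following properties.

* $0<\psi_\theta<1$ on $(-\infty,0)$, and $\psi_\theta\ge1$ on $[0,\frac32]$.
* The only critical point of $\psi_\theta$ is a nondegenerate maximum at $s=(0.48-\theta)^{-1}-\frac23\in(0,\frac32)$.
* The maximum value $\mu(\theta)$ satisfies $\mu'>0$ and $\mu(0)>\psi_0(\frac32)=0.28\,r>\kappa+1$.

We will choose $\chi$ supported in $[1,1+\epsilon]\cup(\mu(0),\infty)$, where $1+\epsilon<\kappa$. Define
$$\mathcal I(\theta)=\int_0^{3/2}e^{-2s}\chi(\psi_\theta(s))\,ds .$$

**Claim.** There is $\theta_0>0$, independent of $\chi$, such that each $\theta\in(0,\theta_0]$ with $\mathcal I(\theta)=4r\theta$ yields a wavefront equal to $\psi_\theta$ on $(-\infty,\frac32]$.

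To prove this, set
$$E(s)=\int_s^3e^{2(s-s')}\chi\big(\psi_\theta(s'-\tfrac32)\big)\,ds'\quad(\tfrac32\le s\le3),\qquad E(s)=0\quad(s\ge3).$$
Let $\varphi=\psi_\theta$ on $(-\infty,\frac32]$, and extend it continuously by solving
$$\varphi'+\tfrac12(\varphi-\kappa)=E\qquad(s\ge\tfrac32).$$
A direct computation gives
$$\psi_\theta'(\tfrac32)+\tfrac12\big(\psi_\theta(\tfrac32)-\kappa\big)=4r\theta=\mathcal I(\theta)=E(\tfrac32),$$
so $\varphi\in C^1(\mathbb R)$. Since $0\le E\le e^3\mathcal I(\theta)$, for $s\ge\frac32$ we have
$$\kappa<\varphi(s)\le\psi_\theta(\tfrac32)+8e^3r\theta<\mu(0),$$
provided $\theta_0$ is small. Therefore $\chi(\varphi(s))=0$ for $s\ge\frac32$.

The factorization $\partial^2-\frac32\partial-1=(\partial-2)(\partial+\frac12)$ now shows that $\varphi$ solves (22) for $s>\frac32$. For $s<\frac32$ the delayed value is below $1$, so (22) is the linear equation solved by $\psi_\theta$. Hence $\varphi$ is a positive classical solution with $\varphi(-\infty)=0$ and $\varphi(+\infty)=\kappa$. This proves the claim.

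**Choice of $\chi$.** Given $n$, take $\delta>0$ small, with $2n\delta\le\theta_0$, and put $\epsilon=\delta^{7/4}$.

* On $[1,1+\epsilon]$, let $\chi(u)$ be $ru-\kappa$ times a smooth cutoff with values in $[0,1]$, equal to $1$ near $1$ and to $0$ near $1+\epsilon$.
* For $j=1,\dots,n$, add a smooth bump with values in $[0,1]$. It equals $1$ where $|u-\mu(2j\delta)|\le\epsilon$ and vanishes where $|u-\mu(2j\delta)|\ge2\epsilon$.

For small $\delta$ the bumps are disjoint and lie above $\mu(0)>\kappa+1$. So $b$ is smooth and bounded, $0<b(u)\le ru$, and $\kappa$ is its only positive fixed point. Also $b$ is constant near $\kappa$.

At $\theta=2j\delta$, the function $\psi_\theta$ stays within $\epsilon$ of its maximum on an interval of length at least $c\sqrt\epsilon$. Hence, for small $\delta$,
$$\mathcal I(2j\delta)\ge c\,\delta^{7/8}>4r\cdot2j\delta .$$

At $\theta=(2j-1)\delta$, every level in the support of $\chi$ is at distance at least $c\delta$ from $\mu(\theta)$. Each such level is crossed at most twice, and with $|\psi_\theta'|\ge c\sqrt\delta$. Hence, for small $\delta$,
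$$\mathcal I((2j-1)\delta)\le Cn\,\epsilon/\sqrt\delta=Cn\,\delta^{5/4}<4r(2j-1)\delta .$$

By continuity, $\mathcal I(\theta)=4r\theta$ has a root in each of the $n$ intervals $((2j-1)\delta,\,2j\delta)$. The corresponding wavefronts are distinct. Each first reaches the level $1$ at $s=0$, so no two are translates. ∎
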